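# The quantum web on KAM tori in a circular billiard with a straight cut

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quantum web of a disk with a straight cut at arbitrarily high energy. In the regime of soft chaos, for all widths outside a set of Hausdorff dimension zero, a positive proportion of the exact eigenfunctions equal individual KAM torus states, up to errors smaller than any power of the wavelength. Their web points form a lattice that dominates the lower edge of the web. The proportion tends to one as the width tends to zero.

## I. Introduction

Let $M_w=\{x^2+y^2<1,\ x>x_0\}$, with $x_0=1-w$, be the unit disk cut to width $w$. The billiard in $M_w$ is integrable at $w=1$ and ergodic for $1<w<2$ [1], the regime of *hard* chaos. For $0<w<1$, the regime of *soft* chaos, it is half of a symmetric lemon billiard. Ree and Reichl [2] compared these regimes using a diagram due to Peres [3], the *quantum web*. If $u_j$ are orthonormal Dirichlet eigenfunctions with eigenvalues $E_j=k_j^2$, the web consists of the points
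$$(E_j,\Lambda_j),\qquad \Lambda_j=\langle \hat p_\theta^2\rangle_j^{1/2}=\|\partial_\theta u_j\|.$$
From about a hundred levels they found that much of the integrable lattice survives soft chaos, while little survives hard chaos.

Persistence of the lattice at high energy is an instance of Percival's conjecture [4], supported numerically for lemon billiards [5]. KAM tori carry very accurate quasimodes [6–8], but these need not be close to eigenfunctions [9]: a nearly degenerate level can mix with a quasimode and displace its web point. Following Hassell's variation of a parameter [10], Gomes disproved quantum ergodicity for almost every member of suitable KAM families [11]. Gomes and Hassell then showed that a positive part of the mass of some eigenfunctions lies on a KAM torus [12]. Full concentration is known, for almost every parameter, in the sharply divided mushroom billiard [13] and on the bouncing-ball orbits of stretched stadia [14]. We know of no published result identifying eigenfunctions with KAM torus states.

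In this paper we make that identification for $M_w$. A family of KAM tori, labeled by an action $I$, carries *torus states* (Sec. III B). Their wave numbers and web ordinates satisfy
$$kI=m+\tfrac12,\qquad k\,\Theta(I,1/k)=2\pi n,\qquad \Lambda^2=k^2\lambda(I,1/k),\tag{1}$$
with integers $n,m$ and smooth functions $\Theta,\lambda$. They therefore lie on a smoothly deformed lattice. We call a set of levels *regular* if its eigenfunctions agree one to one with torus states of a single family, up to phases and errors $O(k^{-\infty})$ in $H^1$. Its web points then obey (1) up to $O(k^{-\infty})$. Let $\rho(w)$ be the supremum of the lower densities of regular sets.

**Theorem.** *There is a set $\mathcal E\subset(0,1)$ of Hausdorff dimension zero with the following properties.*

*(a) Let $w\in(0,1)\setminus\mathcal E$ and $\epsilon>0$. For every sufficiently small $\alpha>0$ and all large $K$, the number of levels with $k_j\le K$ and $\Lambda_j\le\alpha k_j$ lies between the two values*
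$$(1\pm\epsilon)\,\frac{w^{3/2}}{2\pi\sqrt{1-w}}\;\alpha^2K^2 .$$
*All but a fraction $\epsilon$ of these levels belong to a regular set independent of $K$. In particular, $\rho(w)>0$.*

*(b) $\rho(w)\to1$ as $w\to0$ outside $\mathcal E$.*

We borrow two ideas: comparing levels with a slowly moving torus [11], and separating quasi-eigenvalues by their speeds [12]. We add a concavity argument, which forces all states in a narrow energy window to have the same speed, and a counting inequality, which shows that most windows hold one level.

## II. The Classical Billiard

In this section $0<w<1$. The particle has unit velocity $\xi$ and angular momentum $p=x\xi_y-y\xi_x$. The Liouville measure $\mu$ has total mass $2\pi|M_w|$. A bar denotes a time average, which exists for almost every orbit.

### A. The Return Map and Time Averages

Describe a ray leaving the cut by its direction $\beta\in(-\pi/2,\pi/2)$ and by $p$. It meets the arc at polar angle $\theta=\beta-\psi$, where $\psi=\arcsin p$ is the angle of incidence. If it next hits the cut, the new ray $T(\beta,p)$ is
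$$\beta'=2\psi-\beta,\qquad p'=2x_0\sin\beta'-p.\tag{2}$$
We have $p'\,d\beta'-p\,d\beta=d\ell$, with $\ell=2\cos\psi-2x_0\cos\beta'$. The path between the two successive arc reflections has length $\cos\psi+\cos\psi'-2x_0\cos\beta'$. Hence the mean of $\ell$ under an invariant measure is the mean return time.

Let $X$ be a smooth vector field tangent to the cut, and let $\mathbf n$ be the outward normal. The bounded function $\xi\cdot X$ jumps only at the arc, so
$$\overline{\xi\cdot DX\,\xi}=\lim_{t\to\infty}\frac1t\sum_{\rm arc\ hits}2\cos\psi\;X\cdot\mathbf n.\tag{3}$$
The speeds of the quantum levels will be governed by
$$V=\Big(0,\frac{y}{1+x}\Big),\qquad q=2\,\xi\cdot DV\,\xi .$$
On the arc, $V\cdot\mathbf n=1-\cos\theta$. Applying (3) to $V$ and to $(x-x_0,y)$ gives
$$\bar q=2\,\frac{\langle(1-\cos\theta)\cos\psi\rangle}{\langle(1-x_0\cos\theta)\cos\psi\rangle},\tag{4}$$
where the brackets average over arc reflections.

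**Lemma 1.** *For almost every orbit, $\overline{y^2+\xi_y^2}\le C_w\min\big(\bar q,\overline{p^2}\big)$.*

*Proof.* Both $(0,y)$ and $((x-x_0)y^2,0)$ satisfy $X\cdot\mathbf n\le\sin^2\theta\le2V\cdot\mathbf n$ on the arc. By (3),
$$\overline{\xi_y^2}\le\bar q,\qquad \overline{y^2\xi_x^2+2(x-x_0)y\xi_x\xi_y}\le\bar q .$$
Thus $\overline{y^2\xi_x^2}\le6\bar q$. Since $y^2\le y^2\xi_x^2+\xi_y^2$, the first bound follows.

The field $(0,y-y/r)$ vanishes on the arc, and (3) gives $\overline{\xi_y^2}=\overline{\xi_y\,p\,x/r^3}$. As $r\ge x_0$, we get $\overline{\xi_y^2}\le x_0^{-4}\,\overline{p^2}$. The identity $y\xi_x=x\xi_y-p$ gives the second bound. ∎

The function $y^2+\xi_y^2$ vanishes only on the two-bounce orbit along the $x$-axis. So this orbit is the strict minimizer of both time averages.

### B. $M_w$ near the Two-Bounce Orbit

A *KAM family* consists of a smooth symplectic embedding $\chi(\varphi,I)$ of an annulus $\mathbb T\times\mathcal J$ into the domain of $T$, and a perfect set $\mathcal C$ interior to the compact interval $\mathcal J$. The circle $\chi(\cdot,I)$ must enclose area $2\pi I$. For some $\gamma>0$ and all $I\in\mathcal C$ we require
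$$T\chi(\varphi,I)=\chi(\varphi+\omega(I),I),\qquad |e^{il\omega(I)}-1|\ge\gamma|l|^{-3}\quad(l\ne0).\tag{5}$$
For $I\in\mathcal J$, let $\tau(I)$ be the $\varphi$-average of the return time, and let $s(I)$ be the right side of (4) computed with $\varphi$-averages. We call the family *monotone* if $s'>0$ on $\mathcal J$.

We use Moser's small twist theorem in the form due to Lazutkin, Pöschel and Shang [6,15]. Let $\Omega$ be analytic with $\Omega'\ne0$ on a compact interval. Consider exact area-preserving maps
$$(\varphi,J)\mapsto(\varphi+\omega_0+\varepsilon\Omega(J)+\varepsilon f_1,\ J+\varepsilon f_2),\qquad 0<\varepsilon\le1,$$
where the analytic functions $f_1,f_2$ tend to zero on a fixed complex neighborhood of the annulus. Then there are $C^\infty$ foliations by circles that converge in $C^3$ to $J={\rm const}$. Each has a compact set of invariant leaves, of relative measure tending to one, whose rotation numbers obey a common Diophantine condition as in (5).

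Discard countably many leaves to make that set perfect, and take action-angle coordinates for the foliation. On the remaining leaves $I'=I$ and $\partial I'/\partial I=1$, so area preservation gives $\partial\varphi'/\partial\varphi=1$. The result is a KAM family.

The linearization of (2) at the origin is a rotation by $\omega_0$, with $\cos\omega_0=1-2w$. If $\beta$ oscillates with amplitude $B$, then $p$ and $\theta$ have amplitudes $B\sqrt{x_0}$ and $B\sqrt w$, and $I=\frac12B^2\sqrt{wx_0}$.

The map $T$ is composed of a change of sign and the time-one flows of $-2G(p)$ and $2x_0\cos\beta$, where
$$G(p)=\sqrt{1-p^2}+p\arcsin p .$$
These Hamiltonians are even. Their quartic terms $-p^4/12$ and $x_0\beta^4/12$ have total average $I^2/8$. For $w\ne\frac12,\frac34$, the Birkhoff normal form therefore has frequency $\omega_0+I/4$, in agreement with [16].

Put $I=I_*J$ in normal coordinates. The twist theorem applies with $\varepsilon=I_*$ and $f_i=O(I_*^{1/2})$. For fixed $\eta>0$ and small $I_*$, it yields a KAM family with
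$$\mathcal J=[\eta I_*,I_*],\qquad|\mathcal C|\ge(1-2\eta)I_*.\tag{6}$$
As $I_*\to0$, uniformly on its tori,
$$\tau\sim2w,\qquad s\sim c_qI,\qquad\overline{p^2}\sim c_pI,\qquad c_q=\frac1{\sqrt{wx_0}},\quad c_p=\sqrt{\frac{x_0}w}.\tag{7}$$
The rescaled foliations converge in $C^3$, so $s'\to c_q$ and the family is monotone.

We also need a bound covering all orbits. For $b=q$ or $b=p^2$, with $c_b=c_q$ or $c_p$ respectively,
$$\int(\sigma-\bar b)_+\,d\mu\le(1+o(1))\,\frac{2\pi w\,\sigma^2}{c_b}\qquad(\sigma\to0).\tag{8}$$
To prove it, fix a small disk bounded by an invariant circle of $T$. By Lemma 1, orbits that avoid this disk do not contribute when $\sigma$ is small.

Inside the disk, let $t$ be the return time, $\hat b$ the integral of $b$ over one return, and $I_0$ the action of the linearized map. Since $e^{2i\omega_0}\ne1$, there is a quadratic form $g$ with
$$\hat b-g\circ T+g=2wc_bI_0+O(I_0^{3/2}).$$
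The term $g\circ T-g$ integrates to zero over the invariant set $\{\bar b<\sigma\}$. The left side of (8) is therefore at most
$$\int\big(\sigma t-2wc_bI_0+O(I_0^{3/2})\big)_+\,dI_0\,d\varphi .$$
The integrand is supported where $I_0=O(\sigma)$, and there $t=2w+o(1)$. This gives (8).

### C. $M_w$ when $w$ Is Small

A ray leaving the cut at height $y$ has $p=x_0\sin\beta-y\cos\beta$, so $(y,\sin\beta)$ are canonical coordinates. In them,
$$\beta'=\beta-2\theta,\qquad y'=y+(\cos\theta-x_0)(\tan\beta+\tan\beta').$$
Set $\varepsilon=\sqrt{2w}$ and $y=\varepsilon Y$. On compact subsets of $|Y|<1$, $|\beta|<\pi/2$, the map is analytic in $(Y,\beta,\varepsilon)$ and $\theta=\varepsilon Y+O(\varepsilon^2)$. Up to $O(\varepsilon^2)$, it is the time-$\varepsilon$ map of
$$\dot Y=(1-Y^2)\tan\beta,\qquad\dot\beta=-2Y.$$
This Hamiltonian flow conserves $F=(1-Y^2)\cos\beta$. Its orbits with $0<F<1$ are closed and can be parametrized by an angle $\zeta$:
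$$\cos\beta=c:=F\cos^2\zeta+\sin^2\zeta,\qquad Y^2=1-\frac Fc,\qquad dt=\sqrt{\frac c{1+c}}\;d\zeta .$$
The period has positive derivative in $F$. The twist theorem therefore gives a KAM family on $\eta\le F\le1-\eta$ for small $w$.

As $w\to0$, expression (4) converges, with its first derivative in $F$, to
$$\frac{2\langle Y^2c\rangle}{\langle(1+Y^2)c\rangle}=\frac{2Z}{1+2Z},\qquad Z=\Big(\frac1F-1\Big)\langle\sin^2\zeta\rangle ,$$
where the averages use $dt$. The derivative $\partial_F\langle\sin^2\zeta\rangle$ is the covariance of $\sin^2\zeta$ with $\cos^2\zeta/[2c(1+c)]$. The latter is a decreasing function of $\sin^2\zeta$, so the covariance is nonpositive. Thus $\partial_FZ<0$. Since the action decreases with $F$, the family is monotone.

The return time is asymptotic to $2w(1-Y^2)/\cos\beta$, and the area element is $\varepsilon\cos\beta\,dY\,d\beta$. Their product integrates over the whole rectangle to $8\pi w\varepsilon/3\sim2\pi|M_w|$. Choosing $\eta$ small, we conclude that for each $\epsilon>0$ and all small $w$ there is a monotone family with
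$$\int_{\mathcal C}\tau\,dI\ge(1-\epsilon)|M_w|.\tag{9}$$

## III. The Quantum Billiard

### A. Method: Varying the Width

For a smooth vector field $X$ and $f\in H_0^1(M_w)$, put
$$R_X(f)={\rm Re}\int\big(2\,\nabla\bar f\cdot DX\,\nabla f+\bar f\,\nabla f\cdot\nabla\,{\rm div}X\big),\qquad Q=R_V .$$
Here a bar means complex conjugation. The principal symbol of $Q$ is $q$. For smooth $f$ vanishing on the boundary, integration by parts gives Rellich's identity
$$\oint (X\cdot\mathbf n)|\partial_nf|^2=R_X(f)+2\,{\rm Re}\int(\Delta+k^2)\bar f\,\big(X\cdot\nabla f+\tfrac12f\,{\rm div}X\big).\tag{10}$$

The field $(x-1,y)-V$ is tangent to the circle, and its time-$\delta$ flow multiplies $1-x$ by $e^\delta$. It therefore maps $M_w$ onto $M_{we^\delta}$. Transporting $f$ as a half-density gives an $L^2$-unitary map $f\mapsto f_\delta$ that preserves the Dirichlet condition. A change of variables shows that
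$$\|\nabla f_\delta\|^2=\|\nabla f\|^2+\delta D(f)+O(\delta^2\|\nabla f\|^2),\qquad D(f)=Q(f)-2\|\nabla f\|^2,\tag{11}$$
locally uniformly in $w$. Thus $Q$ measures the speed of a level as the width changes.

**Lemma 2.** *For each $w\in(0,1)$ outside a set $\mathcal E_0$ of Hausdorff dimension zero, there is $A>1$ such that the following holds for all large $E$. Any two unit vectors $f,f'$ in the spectral subspace of $[E,E+E^{-A}]$ satisfy $|Q(f)-Q(f')|\le2$.*

*Proof.* Let $t=\ln w$ range over a compact interval, on which $N/C\le E_N\le CN$. By Ky Fan's principle [17], $S_N(t)=E_1+\dots+E_N$ is the minimum of $\sum\|\nabla f_i\|^2$ over orthonormal $N$-tuples. Transporting the eigenfunctions gives
$$S_N(t+\delta)\le S_N(t)+\delta\sum_{i\le N}D(u_i)+C_1N^2\delta^2 .$$
Hence $\tilde S_N=S_N-C_1N^2t^2$ is concave, with slopes $O(N^2)$.

Fix a positive integer $a$ and put $\delta=N^{-a}$. Call $t$ *bad for $N$* if
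$$\tilde S_N(t+\delta)+\tilde S_N(t-\delta)-2\tilde S_N(t)\le-\delta/2 .$$
The slope then drops by at least $1/2$ across $[t-\delta,t+\delta]$. Only $O(N^2)$ such intervals can be disjoint, so the bad points are covered by $O(N^2)$ intervals of length $4\delta$. The points bad for infinitely many $N$ thus form a set of dimension at most $3/a$. Intersect these sets over $a$, and take the union over countably many $t$-intervals. This defines $\mathcal E_0$.

If $w\notin\mathcal E_0$, choose $a$ so that $t$ is bad for only finitely many $N$, and put $A=a+1$. Let $N$ be the first index with $E_N\ge E$. Use $u_1,\dots,u_{N-1},f$ as trial functions at $t+\delta$, and $u_1,\dots,u_{N-1},f'$ at $t-\delta$. If $C_1$ was chosen large enough, (11) gives
$$\tilde S_N(t+\delta)+\tilde S_N(t-\delta)-2\tilde S_N(t)\le2E^{-A}+\delta\,\big(D(f)-D(f')\big).$$
Since $E^{-A}=o(\delta)$ and $t$ is not bad, $D(f)-D(f')>-1$ for large $E$. Exchanging $f$ and $f'$ gives $|D(f)-D(f')|<1$. Finally, $\|\nabla f\|^2$ and $\|\nabla f'\|^2$ differ by at most $E^{-A}$. ∎

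We set $\mathcal E=\mathcal E_0\cup\{\frac12,\frac34\}$. From now on $w$ is fixed, so no dependence of the tori on $w$ is needed.

### B. Torus States

Fix a KAM family and write $h=1/k$. The construction follows [6–8] and uses the calculus of semiclassical Fourier integral operators [18]. We give it because we need the value of $Q$ on the resulting states.

*Reduction to a map.* Let $g(\beta)$ be microlocalized on rays of the family, with $p$ represented by $-ih\partial_\beta$. Define
$$v(x,y)=v_0(x,y)-v_0(2x_0-x,y),\qquad v_0=\frac1\pi\int e^{ik(x\cos\beta+y\sin\beta)}g(\beta)\,d\beta .$$
This solves $(\Delta+k^2)v=0$ and vanishes on the cut.

Let $\mathcal H$ multiply the $l$th Fourier coefficient by $i^lH_l^{(1)}(k)$. Only values $p=l/k$ in a compact subset of $(-1,1)$ matter. There Debye's expansion reads
$$i^lH_l^{(1)}(k)=\Big(\frac2{\pi k\cos\psi}\Big)^{1/2}e^{ikG(p)-i\pi/4}\,(1+O(h)),$$
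with a full series in $h$. Put $f=e^{2ikx_0\cos\beta}g$. On the unit circle, the Jacobi–Anger formula gives
$$v=\big[(\mathcal Hg)(\theta)-(\mathcal H^*f)(-\theta)\big]+\big[(\mathcal H^*g)(\theta+\pi)-(\mathcal Hf)(\pi-\theta)\big].$$
The second bracket is localized where the rays and their mirror images, continued through the cut, meet the removed part of the circle. It is therefore $O(h^\infty)$ on the arc. The first bracket vanishes if
$$Ug=g,\qquad U=e^{-2ikx_0\cos\beta}\,\mathcal P\,\mathcal H(\mathcal H^*)^{-1},\qquad(\mathcal Pg)(\beta)=g(-\beta).\tag{12}$$
The unitary operator $U$ is a transfer operator of Bogomolny's type [19]. It quantizes (2), with phase increment $\ell$ and constant principal symbol.

*Solution of (12).* Quantize $\chi$ by a microlocally unitary operator $W$ with constant principal symbol. The Maslov correction makes $W$ act on antiperiodic functions. It maps $e_m=e^{i(m+1/2)\varphi}$ to a Lagrangian state on the circle $I=h(m+\frac12)$.

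Near $\mathcal C$, the map $\chi^{-1}T\chi$ has a generating function $\varphi'I+\Theta_0(I)+R(\varphi',I)$, with $R$ of zero mean in $\varphi'$. By (5), $R$ vanishes on $\mathcal C$. It vanishes there to infinite order because $\mathcal C$ is perfect. Averaging the phase increment over an invariant circle fixes the constant in $\Theta_0$:
$$\Theta_0=\tau-I\omega,\qquad\Theta_0'=-\omega\qquad\text{on }\mathcal C.\tag{13}$$
We extend $\omega$ by $-\Theta_0'$.

Suppose that ${\rm dist}(I,\mathcal C)\le C_0h$, with $C_0$ a large constant. Every smooth function vanishing on $\mathcal C$ is then $O(h^\infty)$. For smooth periodic $a$,
$$W^*UW(a\,e_m)\sim e^{i\Theta_0/h+i\Theta_1}\,(a+hD_1a+h^2D_2a+\cdots)(\varphi-\omega)\;e_m .$$
The $D_j$ are differential operators depending smoothly on $I$. The phase $\Theta_1$ is independent of $\varphi$, because the principal symbols are constant.

We seek $a\sim1+ha_1+\cdots$ with eigenvalue $e^{i\Theta/h}$, where $\Theta\sim\sum h^j\Theta_j$. At order $h^j$ the equation is
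$$a_j(\varphi-\omega)-a_j(\varphi)=i\Theta_{j+1}+F_j(\varphi,I),$$
with $F_j$ known from earlier orders. Choose $\Theta_{j+1}$ to cancel the mean, and solve by Fourier series. In the $l$th term insert a smooth cutoff in $|l|^3|e^{il\omega}-1|/\gamma$, equal to $0$ below $1/2$ and to $1$ above $1$. Then $a_j$ is smooth in $(\varphi,I)$, and the error vanishes on $\mathcal C$.

Borel summation gives a smooth $\Theta(I,h)$ and a function $g=W(ae_m)$ with $Ug=e^{i\Theta/h}g+O(h^\infty)$. By unitarity we may take $\Theta$ real. Thus (12) holds to all orders under the first two conditions of (1).

In that case $v$ is $O(h^\infty)$, with all derivatives, on the arc and near the corners. A correction of that size enforces the Dirichlet condition. The corrected function, normalized in $L^2$, is the *torus state* with label $(k,I)$.

*Expectation values.* On the arc, $\partial_rv$ is obtained from $\mathcal Hg$ by a pseudodifferential operator with leading symbol $2ik\cos\psi$. By Egorov's theorem, $\int b(\theta)|\partial_rv|^2d\theta$ has a full expansion in $h$ with coefficients smooth in $I$. Its leading term is proportional to $\langle b\cos\psi\rangle$.

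Apply (10) with $X=(x-x_0,y)$ and with $X=V$. The first choice gives the norm of $v$, which is of order a fixed power of $k$, and the second gives $Q(v)$. After normalization,
$$\|(\Delta+k^2)v\|=O(k^{-\infty}),\qquad Q(v)=k^2s(I,h)+O(k^{-\infty}),\tag{14}$$
where $s(I,h)$ is smooth and $s(I,0)=s(I)$.

For the ordinate, apply to the uncorrected Helmholtz solution $f=\partial_\theta v$ the identity
$$2k^2\|f\|^2=\oint\big[(\mathbf r\cdot\mathbf n)(k^2|f|^2-|\nabla f|^2)+2\,{\rm Re}\,(\partial_n\bar f\;\mathbf r\cdot\nabla f)\big].$$
On the arc, the traces are pseudodifferential images of $\mathcal Hg$. On the cut, they are Fourier transforms in $\sin\beta$ of smooth multiples of $g$. Egorov's theorem again gives a full expansion, which is the third relation of (1).

By stationary phase, the semiclassical measure of $v_0$ is arclength along the rays times $d\varphi$. It gives no mass to the boundary, and the two waves in $v$ have disjoint directions. So $v$ converges to the invariant measure on its torus, and $\lambda(I,0)=\overline{p^2}$ on $\mathcal C$.

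*Counting.* By (13), the map $(k,I)\mapsto(n,m)$ has Jacobian $k\tau/2\pi+O(1)$ within $O(h)$ of $\mathcal C$. A unit step in $(n,m)$ changes $I$ by $O(h)$. For large $C_0$, the unit squares around the admissible pairs $(n,m)$ therefore cover the cone over $\mathcal C$. They also lie in cones over shrinking neighborhoods of this closed set. Hence, for continuous $\Phi$,
$$\lim_{K\to\infty}\frac1{K^2}\sum_{\text{labels, }k\le K}\Phi(I)=\frac1{4\pi}\int_{\mathcal C}\Phi\,\tau\,dI .\tag{15}$$

### C. The Quantum Web

Let $w\notin\mathcal E$ and let the family be monotone. Give each label the *window* $|E-k^2|\le k^{-2A-1}$, with $A$ from Lemma 2. By (14) and the spectral theorem, $v$ differs from its projection onto this window by $O(k^{-\infty})$ in $H^1$. So the window contains a level. By Lemma 2, every level in it satisfies
$$Q(u_j)/E_j=s(I,1/k)+O(k^{-2}).\tag{16}$$

For large $k$, distinct labels have disjoint windows. Indeed, if the windows of $(k,I)$ and $(k',I')$ meet, Lemma 2 applies to their union and gives
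$$s(I,1/k)-s(I',1/k')=O(k^{-2}).$$
Monotonicity yields $I-I'=O(k^{-2})$, and also $k-k'=O(k^{-2})$. The integers in (1) then differ by $O(1/k)$, so they are equal. The labels coincide because $(k,I)\mapsto(n,m)$ is locally invertible.

Call a label *single* if its window contains exactly one level, counted with multiplicity. The projection of $v$ is then a multiple of that eigenfunction. **The levels belonging to single labels therefore form a regular set.** It remains to count them.

*Proof of part (b).* Use the family in (9). Let $N\sim|M_w|K^2/4\pi$ be the number of levels below $K+1$. Let $P$ be the number of labels with $k\le K$, and $P_1$ the number that are single. By (15), $P\ge(1-\epsilon-o(1))N$. Disjointness of the windows gives $P_1+2(P-P_1)\le N$. Hence $\rho(w)\ge1-2\epsilon$. ∎

For general $w$, Weyl's law is too crude, and we replace it by a weighted count. Put $b_j=Q(u_j)/E_j$ when $b=q$, and $b_j=\Lambda_j^2/E_j$ when $b=p^2$.

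**Lemma 3.** *For each $\sigma>0$,*
$$\limsup_{K\to\infty}\frac1{K^2}\sum_{k_j\le K}(\sigma-b_j)_+\le\frac1{8\pi^2}\int(\sigma-\bar b)_+\,d\mu .$$

*Proof.* Let $\mu_j$ be positive microlocal lifts of the $u_j$. We use two facts from the proof of quantum ergodicity for piecewise smooth billiards [20,21]. Neither requires ergodicity.

1. In the interior, $8\pi^2K^{-2}\sum_{k_j\le K}\mu_j$ converges to $\mu$.
2. The $\mu_j$ are asymptotically invariant along orbit segments that reflect transversally and avoid the corners. Almost every orbit has this property.

Since $\|u_j\|^2=\|\nabla u_j\|^2/E_j=1$, the first fact also shows that, on average, neither mass nor energy accumulates at the boundary.

Pass to a sequence of $K$ realizing the upper limit, and restrict the sum of the $\mu_j$ to indices with $b_j<\sigma$. By the two facts, a subsequence converges to $f\mu$, with $0\le f\le1$ and $f$ invariant. Then $8\pi^2$ times the upper limit equals
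$$\int(\sigma-b)f\,d\mu=\int(\sigma-\bar b)f\,d\mu\le\int(\sigma-\bar b)_+\,d\mu.\qquad∎$$

*Proof of part (a).* Fix a small $\eta>0$, put $I_*=2\alpha^2/c_p$, and use the family (6). We take $\alpha$ small depending on $\eta$, and then $K$ large. The constants $C$ below depend only on $w$. For $\sigma=c_bI_*$, Lemma 3 and (8) give
$$\sum_{k_j\le K+1}(\sigma-b_j)_+\le(1+\eta)\,\frac{w\sigma I_*}{4\pi}K^2 .\tag{17}$$

First take $b=q$. By (6), (7), (15) and (16), one level from each window already contributes at least
$$(1-C\eta)\,\frac{w\sigma I_*}{4\pi}K^2$$
to the left side. A label that is not single contributes a second time. Therefore
$$\sum_{\text{not single},\ k\le K}(\sigma-s(I))_+\le C\eta\,\sigma I_*K^2 .$$
For $I\le(1-\sqrt\eta)I_*$ we have $\sigma-s(I)\ge\frac12\sqrt\eta\,\sigma$. By (15), there are at most $C\sqrt\eta\,I_*K^2$ labels with larger $I$. So at most $C\sqrt\eta\,I_*K^2$ labels fail to be single.

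Now take $b=p^2$, so that $\sigma=2\alpha^2$. A single label gives $b_j=\lambda(I,0)+o(1)$. By (7) and (15), the regular levels exhaust the right side of (17) up to $C\sqrt\eta\,\sigma I_*K^2$. Every other level with $\Lambda_j\le\alpha k_j$ contributes at least $\sigma/2$. There are thus at most $C\sqrt\eta\,I_*K^2$ such levels.

By (7) and (15), the number of regular levels with $k_j\le K$ and $\Lambda_j\le\alpha k_j$ is
$$(1+O(\sqrt\eta))\,\frac{wK^2}{2\pi}\,\frac{I_*}2=(1+O(\sqrt\eta))\,\frac{w^{3/2}}{2\pi\sqrt{1-w}}\,\alpha^2K^2 .$$
Choosing $\eta$ small in terms of $\epsilon$ completes the proof. ∎

The contrast with hard chaos follows from known results. For $1<w<2$, ergodicity [1] implies quantum ergodicity [21]. Along a set of levels of density one,
$$\frac{\Lambda_j^2}{E_j}\to\frac1{2|M_w|}\int_{M_w}r^2\,dx\,dy>0 .$$
Almost the whole web then collapses onto one ray in the $(k,\Lambda)$-plane, and the count in part (a) is $o(K^2)$ for small $\alpha$.

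### D. Quantum Poincaré Section

For a single label, $\Delta(u_j-v)$ is also $O(k^{-\infty})$ in $L^2$, after adjusting the phase. Since $M_w$ is convex, the same bound holds for $u_j-v$ in $H^2$, and hence for its normal derivative on the arc. The boundary Husimi function of $u_j$ is therefore $O(k^{-\infty})$ outside any fixed neighborhood of one circle of the family.

If single labels have $I\to I_\infty$, the eigenfunctions converge to the invariant probability measure on the torus $I_\infty$, with all of their mass. These limiting actions form a closed set. It has positive Lebesgue measure, because otherwise (15) would give the single labels density zero.

## IV. Conclusions

Outside a set of widths of Hausdorff dimension zero, the quantum web separates soft from hard chaos at arbitrarily high energy. In soft chaos it contains a lattice of positive density, accurate to all orders in the wavelength, and each of these eigenfunctions lives on a single torus. The lattice dominates the lower edge of the web, and for thin billiards it contains all but an arbitrarily small fraction of the levels. In hard chaos almost all points approach one ray.

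We have not treated the exceptional widths, which include $w=\frac12$, or the eigenfunctions of the chaotic region. We have also not shown that $\rho(w)$ equals the full regular fraction of phase space at a fixed width.
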